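# Sparse temporal graphs can be explored in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T(n,\Delta)$ be the worst-case time needed to visit all $n$ vertices of a temporal graph whose snapshots are connected and have maximum degree at most $\Delta$. For constant $\Delta$, the known bounds were $\Omega(n\log n)$ and $O(n^{3/2}\sqrt{\log n})$. We improve them to $\Omega(n\log^2 n)$ and $O(n\log^3 n)$, and prove the same two bounds for planar underlying graphs. For $\Delta\ge\log^{1+\varepsilon}n$ we determine the answer up to a constant factor:
$$T(n,\Delta)=\Theta\big(\Delta n\,\log_\Delta n\,\log(2n/\Delta)\big).$$
We also show that if the underlying graph has $m$ edges, then one fixed route visits all vertices in $O((x+1)m\log^3 n)$ steps, whichever $x$ connections are delayed.

## 1. Introduction

A *temporal graph* is a sequence $(G_1,G_2,\dots)$ of graphs, called *snapshots*, on a common set $V$ of $n$ vertices. Their union is the *underlying graph*. A *walk* from $(v_s,s)$ to $(v_t,t)$ is a sequence $v_s,\dots,v_t$ in which, for $s<i\le t$, either $v_i=v_{i-1}$ or $v_{i-1}v_i\in E(G_i)$. **Throughout, every snapshot is connected**, and the whole sequence is known in advance.

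Füchsle, Molter, Niedermeier and Renken [8] asked when a fixed route through a temporal network can be trusted despite delays. They proved that deciding this is NP-complete even on very sparse networks. We study the complementary question of what can always be guaranteed when the network is sparse and never disconnected. Even without delays, its central case has been open for a decade: how long does it take to visit every vertex?

The *exploration time* is the least $T$ such that, from every start vertex at time $0$, some walk visits all vertices by time $T$. For $2\le\Delta<n$, let $T(n,\Delta)$ be its maximum over temporal graphs whose snapshots have maximum degree at most $\Delta$. Determining $T(n,\Delta)$ is Problem 1.1 of [3].

### Previous results

Michail and Spirakis [14] introduced temporal exploration and showed that $O(n^2)$ steps suffice. Erlebach, Hoffmann and Kammer [5] showed that this is tight in general, and began the study of sparse instances.

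*Upper bounds.* For constant $\Delta$, the bound was improved to $O(n^2/\log n)$ in [7] and to $O(n^{7/4})$ in [6]. The best previous bound is $O(n^{3/2}\sqrt{\bar\Delta\log n})$, due to Bastide, Groenland, Michel, Rambaud and Smolarova [3]. Here
$$\bar\Delta=\frac1n\sum_v\max_t\deg_{G_t}(v).$$
This was also the best bound for planar underlying graphs. For bounded treewidth, Adamson and Spirakis [2] obtained $O(n^{4/3}\log^{5/2}n)$. Near-linear bounds were known in special cases, such as $2\times n$ grids [5], snapshots missing few edges [13], highly symmetric instances [10], and independent identically distributed snapshots of bounded degree [3].

*Lower bounds.* The best bound for planar graphs and for constant degree was $\Omega(n\log n)$ [5, 1]. Carnevale [4] recently proved $\Omega(\Delta n\log(2n/\Delta))$, even when the underlying graph has maximum degree $\Delta$.

### New results

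**Theorem 1.** Let $g\ge2$ be an integer and let $\ell=\lceil\log_g n\rceil$. Then
$$T(n,\Delta)=O\big(n\,\ell\,(\Delta+g\ell)\,\log(2n/\Delta)\big),$$
with an absolute implied constant. Such an exploration can be found in deterministic polynomial time.

**Theorem 2.** For all $2\le\Delta<n$,
$$T(n,\Delta)=\Omega\big(\Delta n\,\log_\Delta n\,\log(2n/\Delta)\big).$$
Moreover, $\Omega(n\log^2n)$ steps can be necessary when the underlying graph is planar with maximum degree $3$.

**Corollary 3.**

- **(a)** For fixed $\varepsilon>0$ and $\log^{1+\varepsilon}n\le\Delta<n$, we have $T(n,\Delta)=\Theta(\Delta n\log_\Delta n\log(2n/\Delta))$.
- **(b)** For every $\Delta$, the bounds of Theorems 1 and 2 differ by a factor $O(\log_\Delta n)$ for a suitable $g$.
- **(c)** The exploration time is always $O(\bar\Delta n\log^3n)$. It is therefore $O(m\log^3n)$ if the underlying graph has $m$ edges. In particular, it is $O(n\log^3n)$ for planar graphs and for bounded treewidth.
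- **(d)** If two moves per step are allowed, then $O(n\log^3 n)$ steps suffice without any sparsity assumption.

The previous bound for (d) was $O(n^{3/2}\sqrt{\log n})$ [3].

The method also handles delays. As in [8], a *route* is a sequence of vertices, and a walk *follows* it if the walk visits exactly that sequence, apart from waiting. An *appearance* is a pair $(e,t)$ with $e\in E(G_t)$.

**Theorem 4.** Suppose the underlying graph has $m$ edges, and let $x\ge0$. From every start vertex there is a route through all vertices with the following property. After any $x$ appearances are deleted, some walk still follows the route and finishes within $O((x+1)m\log^3n)$ steps.

A walk that avoids the delayed appearances is unaffected by the delays. The route is thus $x$-delay-robust in the sense of [8], for every delay length. We also show that $\Omega(xm)$ steps can be necessary.

### Method

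The main difficulty in exploration is to avoid counting repeated visits as progress. For each vertex and time, we take the random walk ending there whose vector of miss probabilities has the smallest Euclidean norm. Pythagoras' inequality makes the squared norm a potential. If this potential falls slowly, connectivity forces the vectors into few clusters at every scale. The vector at $v$ vanishes in coordinate $v$, and a chaining argument then shows that all the vectors are already short.

## 2. A Euclidean potential

A *point* is a pair $(v,t)$ with $v\in V$ and an integer $t\ge0$. Write $p\preceq q$ if there is a walk from $p$ to $q$. This is a partial order. The set of reachable vertices grows at every step until it equals $V$, so
$$(v,t)\preceq(w,t+n)\qquad\text{for all }v,w,t.\tag{1}$$

For a point $p$, consider all sets $U\subseteq V$ such that some walk starting anywhere at time $0$ and ending at $p$ visits every vertex outside $U$. Let $Q(p)\subseteq[0,1]^V$ be the convex hull of their indicator vectors. Let $u(p)$ be the element of $Q(p)$ of minimum Euclidean norm, and put $\Phi(p)=\|u(p)\|^2$.

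**Lemma 5.**

- **(P1)** $u_v(v,t)=0$ for all $v$ and $t$.
- **(P2)** If $p\preceq q$, then $\|u(p)-u(q)\|^2\le\Phi(p)-\Phi(q)$.
- **(P3)** Some walk from time $0$ to $p$ misses at most $\sqrt{n\Phi(p)}$ vertices.

*Proof.* Setting coordinate $v$ to zero maps $Q(v,t)$ into itself. This gives (P1).

If $p\preceq q$, then $Q(p)\subseteq Q(q)$. Minimality of $u(q)$ gives $\langle u(p)-u(q),u(q)\rangle\ge0$, which is equivalent to (P2).

Finally, $u(p)$ is a convex combination of indicator vectors of admissible sets $U$. One of these has $|U|\le\|u(p)\|_1\le\sqrt{n\Phi(p)}$. ∎

The upper bound follows from the next proposition.

**Proposition 6.** Let the snapshots have maximum degree at most $\Delta$, and let $u,\Phi$ be any maps satisfying (P1) and (P2). Let $z$ be a point at time $t_0+2n$. Put $M=\max_v\Phi(v,t_0)$ and $\Lambda=M-\Phi(z)$. Then, with $g,\ell$ as in Theorem 1,
$$\|u(z)\|^2\le300\,\ell\,(\Delta+g\ell)\,\Lambda.$$

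## 3. Proof of Proposition 6

By (P2), $\Phi$ is nonincreasing along $\preceq$. Together with (1), this shows that every point $p$ with time in $[t_0,t_0+n]$ satisfies
$$\Phi(z)\le\Phi(p)\le M,\qquad\|u(p)-u(z)\|^2\le\Lambda.\tag{2}$$
If $\Lambda=0$, then (2) and (P1) give $u(z)=0$. So assume $\Lambda>0$.

Let $I=\{t_0,\dots,t_0+n-1\}$. For $t\in I$, define
$$c_t(v,w)=\|u(v,t)-u(w,t)\|^2,\qquad J(w,t)=\Phi(w,t)-\Phi(w,t+1)\ge0.$$
Telescoping gives
$$\sum_{w\in V}\sum_{t\in I}J(w,t)\le n\Lambda.\tag{3}$$

### 3.1 Covering at one scale

**Lemma 7.** Let $N$ be a positive integer and $\eta=\Lambda/N$. There are sets $A_t,B_t\subseteq V$, for $t\in I$, such that:

1. For every $v\in V$ and $t\in I$, some $a\in A_t\cup B_t$ has $c_t(v,a)\le25\eta$.
2. $\sum_{t\in I}|A_t|\le4nN$.
3. Every $a\in B_t$ has a neighbour $w\in A_t$ in $G_{t+1}$ with $J(w,t)>\eta$ and $c_t(a,w)\le25J(w,t)$.

*Proof.* Partition $[\Phi(z),M]$ into $N$ intervals of length $\eta$. Their preimages under $\Phi$ partition $V\times I$ into *slabs*. Call a set of points *convex* if it contains $r$ whenever it contains $p$ and $q$ with $p\preceq r\preceq q$. Slabs are convex. By (P2), the vectors of two comparable points of one slab are at distance at most $\sqrt\eta$.

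We treat each slab separately. Each will contribute at most $4n$ to $\sum_t|A_t|$.

**Step 1: cells.** Let $Y$ initially be the slab, and repeat the following until $Y$ is empty. Choose $p\preceq q$ in $Y$ with the largest time difference, allowing $p=q$. Define the *diamond*
$$D=\{r:p\preceq r\preceq q\}.$$
Its *cell* $C$ consists of the points of $Y$ comparable with some point of $D$. Remove $C$ from $Y$.

The points incomparable with every point of $D$ form a convex set. Hence $Y$ stays convex, and $D\subseteq C$ at every stage. In particular, points of different diamonds of the slab are incomparable.

Every point of $C$ is above $p$ or below $q$. This has two consequences. First, $u(C)$ has diameter at most $3\sqrt\eta$. Second, by the choice of $p$ and $q$, the time of every point of $C$ lies between the times of $p$ and $q$.

Write $D(t)=\{v:(v,t)\in D\}$. Since $D$ contains a walk from $p$ to $q$, we have $D(t)\ne\emptyset$ whenever $C$ has a point at time $t$. So it suffices to cover the time-$t$ points of $C$ for every pair $(D,t)$ with $D(t)\neq\emptyset$.

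**Step 2: pairs with $D(t)\ne D(t+1)$ or $D(t)=V$.** Put one vertex of $D(t)$ into $A_t$. By the diameter bound, this gives property 1 for the time-$t$ points of the cell.

Each vertex occurs in at most one diamond of the slab, and does so during an interval of time. Thus at most $2n$ pairs have $D(t)\ne D(t+1)$. At most $|I|=n$ pairs have $D(t)=V$. This step contributes at most $3n$.

**Step 3: pairs with $D(t)=D(t+1)\ne V$.** As $G_{t+1}$ is connected, it has an edge $aw$ with $a\in D(t)$ and $w\notin D(t)$. Put $w$ into $A_t$. If $J(w,t)>\eta$, also put $a$ into $B_t$.

Within one slab, a vertex can serve as $w$ at only one time, though possibly for several diamonds at that time. The argument adapts the "recording" argument of [3]. Suppose $(D,t)$ and $(D',t')$ use edges $aw$ and $a'w$, with $t<t'$. Then
$$(a,t)\preceq(w,t+1)\preceq(w,t')\preceq(a',t'+1).$$
The first point is in $D$ and the last is in $D'$, so $D=D'$. Convexity gives $w\in D(t+1)=D(t)$, a contradiction. This step therefore contributes at most $n$, which proves property 2.

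It remains to bound distances in Step 3. The edge $aw$ gives both $(w,t)\preceq(a,t+1)$ and $(a,t)\preceq(w,t+1)$. Therefore
$$
\begin{aligned}
\|u(w,t)-u(a,t+1)\|^2
&\le J(w,t)+\Phi(w,t+1)-\Phi(a,t+1)\\
&\le J(w,t)+\Phi(a,t)-\Phi(a,t+1)\\
&\le J(w,t)+\eta.
\end{aligned}
$$
Since $(a,t+1)\in C$, every $(v,t)\in C$ satisfies
$$c_t(v,w)\le\Big(3\sqrt\eta+\sqrt{J(w,t)+\eta}\Big)^2\le25\max\{\eta,J(w,t)\}.$$
If $J(w,t)\le\eta$, this gives property 1. Otherwise $a\in B_t$, and $c_t(v,a)\le9\eta$ gives property 1. Taking $v=a$ in the display gives property 3. ∎

### 3.2 Chaining the scales

Put $\eta_i=\Lambda/g^i$. For $i=1,\dots,\ell$, apply Lemma 7 with $N=g^i$ to obtain sets $A^i_t$ and $B^i_t$.

For each $t\in I$ we build a rooted tree whose nodes carry vectors. Level $0$ consists of the root, which carries $u(z)$. Level $i$ has an *A-node* for each element of $A^i_t$ and a *B-node* for each element of $B^i_t$. There is also a *terminal node* for each $v\in V$. A node representing $v$ carries $u(v,t)$.

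The *cost* of an edge is the squared distance between the vectors at its ends. By (2) and property 1, for $0\le i\le\ell$, every vector $u(v,t)$ is within cost $25\eta_i$ of a node of level $i$. Choose parents as follows.

- A terminal node is joined to a nearest node of level $\ell$.
- An A-node of level $i$ is joined to a nearest node of level $i-1$.
- For a B-node of level $i$, fix the neighbour $w$ given by property 3. If $J(w,t)\le\eta_{i-1}$, join the B-node to the A-node of $w$ in level $i$. Otherwise join it to a nearest node of level $i-1$.

Each tree has depth at most $2\ell+1\le3\ell$. We bound the total cost of all $n$ trees.

The parent edges of terminal nodes cost at most $25n^2\eta_\ell\le25n\Lambda$.

The parent edges of A-nodes cost at most
$$\sum_{i=1}^{\ell}4ng^i\cdot25\eta_{i-1}=100\,g\ell\,n\Lambda.$$

Charge the parent edge of a B-node to its pair $(w,t)$. A fixed pair is charged at level $i$ only if $\eta_i<J(w,t)$. It then receives at most $\Delta$ charges at that level, each at most $25\min\{J(w,t),\eta_{i-1}\}$. For any $J\ge0$,
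$$\sum_{i\ge1:\ \eta_i<J}\min\{J,\eta_{i-1}\}\le J+J\big(1+g^{-1}+g^{-2}+\cdots\big)\le3J.$$
By (3), these edges cost at most $75\Delta n\Lambda$ over all levels together.

The total is at most $100(\Delta+g\ell)n\Lambda$. Hence one of the trees has cost at most $100(\Delta+g\ell)\Lambda$. For an edge $e$ of that tree, let $\delta_e$ be the difference of the vectors at its ends.

By (P1), coordinate $v$ vanishes at the terminal node of $v$. Cauchy–Schwarz along the path from that node to the root gives
$$u_v(z)^2\le3\ell\sum_e(\delta_e)_v^2,$$
where we may extend the sum to all edges of the tree. Summing over $v$,
$$\|u(z)\|^2\le3\ell\sum_e\|\delta_e\|^2\le300\,\ell\,(\Delta+g\ell)\,\Lambda.\qquad∎$$

## 4. The upper bounds

**Proof of Theorem 1.** Let $R=300\ell(\Delta+g\ell)$ and $M(t)=\max_v\Phi(v,t)$. For a point $z$ at time $t+2n$, Proposition 6 gives $\Phi(z)\le R\,(M(t)-\Phi(z))$. By (1),
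$$M(t+3n)\le\Phi(z)\le\Big(1-\frac1{R+1}\Big)M(t).$$
Since $M(0)\le n$, we reach $M(t)\le\Delta^2/n$ at a time $t=O(nR\log(2n/\Delta))$. By (P3), some walk has then missed at most $\Delta$ vertices. By (1), it can visit these in $\Delta n$ further steps.

To prescribe the start vertex, apply this argument to $(G_{n+1},G_{n+2},\dots)$. Use the first $n$ steps to reach the start of the resulting walk.

*The algorithm.* If the claimed bound exceeds $n^2$, visit the vertices one at a time. Otherwise only times $t\le n^2$ matter, and we replace $u$ by a computable version.

Put $u(v,0)=\mathbf 1_{V\setminus\{v\}}$. For $q=(v,t)$ with $t>0$, take all vectors $u(p)$ with $p\prec q$ and set their coordinate $v$ to zero. Let $y$ be the minimum-norm point of their convex hull. This is a convex quadratic program with rational data, so it can be solved exactly in polynomial time [12]. Obtain $u(q)$ by rounding each coordinate of $y$ up to a multiple of $n^{-5}$.

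Apply the projection inequality of Lemma 5 and add $u_v(p)^2$ to both sides. This gives
$$\|u(p)-y\|^2+\|y\|^2\le\|u(p)\|^2\qquad(p\prec q).$$
Rounding increases the left side by at most $4n^{-4}$. So (P1) and (P2) hold with
$$\Phi(v,t)=\|u(v,t)\|^2+4(n^2-t)/n^4.$$
Whenever $\Phi(z)>\Delta^2/n$, we have $\|u(z)\|^2\ge\Phi(z)/2$. The argument above, with $2R$ in place of $R$, therefore yields a point $q$ with $\|u(q)\|_1\le\Delta$.

Now construct a chain of points backwards from $q$. Let $U$ be the set of vertices that do not yet occur in the chain. On $U$, the vector of the current point dominates a convex combination of the vectors of its predecessors. So we can move to a predecessor without increasing $\sum_{v\in U}u_v$. At time $0$ this sum equals $|U|$. Any walk through the chain thus misses at most $\Delta$ vertices. ∎

**Proof of Corollary 3.** For (a), take $g=\max\{2,\lfloor\Delta/\log n\rfloor\}$. Then $g\ell=O(\Delta)$. Also $\Delta/\log n\ge\Delta^{\varepsilon/(1+\varepsilon)}$, so $\ell=O_\varepsilon(\log_\Delta n)$. Theorem 2 gives the matching lower bound. For (b), take $g=\Delta$.

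For (c), put $d=\lceil\bar\Delta\rceil$. Replace each vertex $v$ by a permanent path of $\lceil\max_t\deg_{G_t}(v)/d\rceil$ copies. In each snapshot, distribute the edges at $v$ among its copies, at most $d$ to each. The new snapshots are connected, have at most $2n$ vertices, and have maximum degree at most $d+2$. Explorations project to explorations of the original graph, so Theorem 1 with $g=2$ applies. Note that $\bar\Delta\le2m/n$.

For (d), the square of a connected graph has a spanning tree of maximum degree at most $3$ [6]. Apply Theorem 1 to these trees. ∎

## 5. The lower bounds

We may assume that $n$ is large. The construction hides targets at the leaves of a tree and reshuffles them at every scale.

Reassigning targets between phases is the mechanism of Carnevale's bound [4]. Our rotating hub is a variant of the gadgets in [5, 4]. The multiscale estimate is modelled on the $O(1/h)$ probability that a critical branching process survives $h$ generations, an effect also used for group Steiner trees in [9].

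### 5.1 Hubs

A *hub of delay $L$* is a set of at most $3L+1$ vertices that connects some given vertices, its *ports*, in every snapshot. A walk passing through it from one port to another must spend at least $L$ time steps inside it.

For three ports, use a permanent subdivided star with $L$ inner vertices on each leg.

For more ports, use a permanent cycle on $\mathbb Z_{3L}$, and join all ports to vertex $2t$ in $G_t$. A walk entering at step $t$ and leaving at step $t+k$ has displacement $e$ along the cycle, where $|e|\le k-1$ and $e\equiv2k\pmod{3L}$. Since $0<2k-e<3k$, this forces $k>L$. The maximum degree is the number of ports plus two.

### 5.2 The multiscale construction

**Proposition 8.** Let $2\le b\le n^{1/10}$. There is a temporal graph with at most $n$ vertices, snapshot degree at most $\max\{6,b+3\}$, and exploration time $\Omega(bn\log_bn\log n)$. For $b=2$, its underlying graph is planar with maximum degree at most $6$, and $G_{3t-2}=G_{3t-1}=G_{3t}$ for all $t$.

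*Proof.* Set
$$h=\Big\lfloor\frac{\log_bn}{10}\Big\rfloor,\qquad K=b^h,\qquad\sigma=3\Big\lfloor\frac{n}{600\,h\,b^{h-1}}\Big\rfloor.$$

**The tree.** Take the nodes of a complete $b$-ary tree of height $h$. The leaves have level $0$ and are numbered $1,\dots,K$ from left to right. Connect each node of level $j\ge1$ and its $b$ children by a hub of delay
$$L_j=16\sigma b^{j-1}.$$
We say that this hub has level $j$. In total, the hubs have at most $49h\sigma b^{h-1}\le n/4$ vertices.

**Time blocks.** Let $\omega_j$ be the largest power of two not exceeding $j+16$, and put $P_j=\sigma b^j\omega_j$. Then $P_0=L_1$ and $P_j/P_{j-1}\in\{b,2b\}$. Divide the steps $1,2,\dots$ into consecutive *$j$-blocks* of length $P_j$. The $0$-blocks are called *phases*.

A *random trajectory* $\beta$ assigns a leaf to each phase, as follows. A leaf is specified by $h$ digits, where digit $j\in\{0,\dots,h-1\}$ selects its level-$j$ ancestor among that ancestor's siblings. Resample digit $j$ uniformly and independently at the start of each $j$-block. The level-$j$ ancestor of $\beta$ is then constant during each $j$-block.

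**The board.** The board lets targets follow such trajectories within a planar graph. A column of *stretch* $e$ is a path on vertices $1,\dots,K+e$. A *gadget* is a sequence of columns with stretches
$$0,1,\dots,K-1,K-2,\dots,1.$$
Place $\lfloor\sqrt n\rfloor$ gadgets in a row. Between adjacent columns of stretches $e$ and $e+1$, join vertex $y$ of the shorter column to vertices $y$ and $y+1$ of the longer. The board is planar, has maximum degree at most $6$, and has $O(\sqrt nK^2)=o(n)$ vertices. Permanently join each leaf $\gamma$ to vertex $\gamma$ of the board's first column. For $b=2$, the whole underlying graph is planar.

Give each gadget an independent random trajectory. When its current value is $\beta$, vertex $y$ in a column of stretch $e$ is *owned* by the integer in $[y-e,y]$ nearest to $\beta$. In that column, leaf $\gamma$ therefore owns
$$\{\gamma\}\ \text{ if }\gamma<\beta,\qquad\{\beta,\dots,\beta+e\}\ \text{ if }\gamma=\beta,\qquad\{\gamma+e\}\ \text{ if }\gamma>\beta.$$
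A board edge is present exactly when its ends have the same owner. The vertices owned by a leaf form a connected *territory* attached to that leaf. Hence every snapshot is connected.

The *target* of a gadget is vertex $K$ in its column of stretch $K-1$. Its owner is always $\beta$.

If $\beta$ varies within an interval, then the owner of each vertex of the gadget either stays constant or stays in that interval. The leaves below a node form an interval. Consequently:

> (∗) During a $j$-block, the union of the territories of the leaves below any level-$j$ node does not change.

**The chance of catching one trajectory.** Fix any outcome of the construction and any walk in it. Since $L_1=P_0$, the walk meets at most one territory in each phase. Its *itinerary* records the corresponding leaf, or "none", for each phase. An itinerary *catches* a trajectory if they agree in some phase.

Take a fresh random trajectory. For a $j$-block $I$ and a level-$j$ node $y$, let $f(I,y)$ be the probability that it is caught during $I$, given that it lies below $y$ during $I$. Put $F(I)=\sum_yf(I,y)$.

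Let $Z_j$ consist of the board, the tree nodes of level at most $j$, and the hubs of level at most $j+1$. Let $\tau_j(I)$ count the times in $I$ at which the walk is in $Z_j$. Define
$$\kappa_j=\frac{16}{\sigma b^j(j+16)^2},\qquad\text{so that}\qquad\frac8{j+16}<\kappa_jP_j\le\frac{16}{j+16}.\tag{4}$$

**Claim.** Every $j$-block $I$, for $0\le j\le h$, satisfies $F(I)\le\kappa_j\tau_j(I)$.

We use induction on $j$, and may assume $F(I)>0$.

For $j=0$, we have $F(I)=1$. The walk meets the board and has no time to cross a level-$1$ hub, so $\tau_0(I)=P_0=1/\kappa_0$.

Let $j\ge1$ and put $\theta=1-2/(j+16)$. Then $\kappa_j\ge\theta\kappa_{j-1}/b$. Split $I$ into its $(j-1)$-blocks $I_1,\dots,I_r$, where $r\in\{b,2b\}$. The digits below $j$ are independent in different sub-blocks, so
$$f(I,y)=1-\prod_{i=1}^r\Big(1-\frac1b\sum_{y'\text{ child of }y}f(I_i,y')\Big).\tag{5}$$

Choose $y$ with $f(I,y)>0$. Its *region* consists of $y$ and all tree nodes, hubs and territories below it. The walk meets this region during $I$. By (∗), the region is a fixed vertex set throughout $I$. Its only connection to the rest of the graph is the hub above $y$, which exists if $j<h$.

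*Case 1: at some time in $I$, the walk is outside both the region and the hub above it.* Then it crosses that hub during $I$. It therefore spends at least $L_{j+1}\ge2P_j/(j+16)$ steps in $Z_j\setminus Z_{j-1}$. Hence $\sum_i\tau_{j-1}(I_i)\le\theta\tau_j(I)$. By (5) and induction,
$$F(I)\le\frac1b\sum_iF(I_i)\le\frac{\theta\kappa_{j-1}}b\,\tau_j(I)\le\kappa_j\tau_j(I).$$

*Case 2: otherwise.* Then $\tau_j(I)=P_j$ and $F(I)=f(I,y)$. Put $\rho=\kappa_{j-1}P_{j-1}$. By induction, $F(I_i)\le\rho$. By (4), $\rho\le1$ and $1-\rho/4\le\theta$. Using (5) and $(1-\rho/b)^b\ge(1-\rho/2)^2$, we get
$$
\begin{aligned}
F(I)&\le1-(1-\rho/b)^r\le\frac rb\Big(1-(1-\rho/b)^b\Big)\\
&\le\frac rb\,\rho\,(1-\rho/4)\le\frac{\theta\kappa_{j-1}}bP_j\le\kappa_j\tau_j(I).
\end{aligned}
$$
This proves the claim.

**A union bound.** Run the construction for $S=\lfloor h\ln n/160\rfloor$ consecutive $h$-blocks, and then repeat the last snapshot. By the claim and (4), a fresh trajectory is caught in any one $h$-block with probability at most $16/(h+16)$. Its values in different $h$-blocks are independent. So it escapes throughout with probability at least
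$$(1+16/h)^{-S}\ge n^{-1/10}.$$

Call an itinerary *feasible* if it arises from some walk in some outcome of the construction. The set of feasible itineraries is not random. A fixed feasible itinerary catches all $\lfloor\sqrt n\rfloor$ gadget trajectories with probability at most $\exp(-\Omega(n^{2/5}))$.

There are $SK\omega_h/16=O(n^{1/10}\log^3n)$ phases, and hence at most $\exp(O(n^{1/10}\log^4n))$ itineraries. So in some outcome, no feasible itinerary catches every trajectory. In that outcome, every walk from the root misses some target for at least
$$SP_h=\Theta\big(h\log n\cdot\sigma b^hh\big)=\Theta(bnh\log n)$$
steps.

Finally, for $b=2$ the snapshots change only between phases, and $3$ divides $P_0$. ∎

### 5.3 Proof of Theorem 2

The root in Proposition 8 has degree one. We can pad to exactly $n$ vertices by attaching a permanent path there, which does not shorten exploration.

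**The range $6\le\Delta\le n^{1/10}$.** Apply Proposition 8 with $b=\Delta-3$.

**The range $2\le\Delta\le5$.** Take $b=2$ and pad. The cube of every connected graph has a Hamilton path [11]. Let $G'_t$ be a Hamilton path in the cube of $G_{3t}$. An exploration of $(G'_t)$ in $T$ steps gives an exploration of $(G_t)$ in $3T$ steps. Thus $T(n,2)=\Omega(n\log^2n)$.

**Planar graphs of maximum degree three.** Take $b=2$, with $\lfloor n/6\rfloor$ in place of $n$. Replace each vertex of underlying degree $d$ by a permanent path of $d$ vertices, one for each incident edge in the planar cyclic order. Then pad. The result is planar with maximum degree $3$, and its explorations project to explorations of the original graph.

**The range $\Delta>n^{1/10}$.** Here $\log_\Delta n<10$, so the required bound is Carnevale's [4]. We include a short proof for our setting.

Take one hub of delay $L=\lfloor n/10\rfloor$ with $b=\min\{\Delta-2,\lfloor n/100\rfloor\}$ ports. The remaining vertices, at least $n/2$ of them, are targets. Use $S=\lfloor\frac12\log_2(n/b)\rfloor$ phases of length $\lfloor b/4\rfloor L$. In each phase, every target picks a port uniformly and independently. The targets at a port form a path hanging from it.

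A walk meets at most $b/2$ of these paths per phase. There are at most $2^{bS}$ ways to specify which. For each specification, a target escapes with probability at least $2^{-S}\ge\sqrt{b/n}$. The probability that some specification catches all targets is therefore at most
$$\exp\Big(\frac b2\ln\frac nb-\frac b2\sqrt{\frac nb}\Big)<1.$$
So in some outcome, exploration from a port takes more than $S\lfloor b/4\rfloor L=\Omega(\Delta n\log(2n/\Delta))$ steps. ∎

## 6. Delay-robust exploration

**Proof of Theorem 4.** Put $k=x+1$ and $W=km$. For $s\le t$, say that there is a *hop* $(a,s)\to(b,t)$ if $a=b$, or if $ab$ appears in at least $k$ of $G_{s+1},\dots,G_t$. A chain of hops defines a route that can still be followed on time after any $x$ deletions.

In this section, $\preceq$ denotes reachability by hops. Until the reachable set equals $V$, every snapshot has an edge leaving it. Each edge can do so at most $k$ times. Hence (1) holds with $W$ in place of $n$.

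Define $u$ and $\Phi$ using chains of hops. Lemma 5 holds with the same proof. Take $I=\{t_0,\dots,t_0+W-1\}$ and a point $z$ at time $t_0+2W$. Define $\Lambda$, $\eta=\Lambda/N$ and the slabs as before. We prove the following replacement for Lemma 7.

**Claim.** There are sets $A_t$ with $\sum_{t\in I}|A_t|\le15WN$ such that, for all $v\in V$ and $t\in I$, some $a\in A_t$ has $c_t(v,a)\le25\eta$.

Call a set $Y$ of points *closed* if it contains $(b,\tau)$ whenever there are hops $(a,s)\to(b,\tau)\to(a,t)$ with $(a,s),(a,t)\in Y$. Slabs are closed. If $Y$ is closed, then each set $Y_a=\{t:(a,t)\in Y\}$ is an interval.

A *$Y$-hop* is a hop $(a,s)\to(b,t)$ between points of $Y$ such that every time from $s$ to $t$ lies in $Y_a\cup Y_b$. Let $\preceq_Y$ denote reachability by $Y$-hops. Both hops in the definition of "closed" are $Y$-hops when $Y$ is closed.

Let $Y$ initially be a slab, and repeat the following until it is empty. Choose $p\preceq_Yq$ with the largest time difference. Let $I'$ be the interval of times from $p$ to $q$, and define:

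- $S$, the points of $Y$ with time in $I'$ that are above $p$ or below $q$ in $\preceq_Y$;
- the *core* $H$, the points lying between two points of $S$ in $\preceq_Y$;
- the *cell* $C$, the points comparable in $\preceq_Y$ with some point of $S$.

Then remove $C$ from $Y$.

We have $S\subseteq H\subseteq C$. By the observation on $Y$-hops above, both $H$ and $Y\setminus C$ are closed. If a vertex occurs in $H$, then all its points in $Y$ belong to $C$. So different cores of a slab use disjoint sets of vertices.

The definition of a $Y$-hop, applied along a chain from $p$ to $q$, shows that $S$ has a point at every time of $I'$. By the choice of $p$ and $q$, the cell occupies at most $3|I'|$ times. Any two points of $C$ are linked, through $S$, $p$ and $q$, by at most five comparabilities within the slab. Thus $u(C)$ has diameter at most $5\sqrt\eta$.

For each $t\in I'$ with $H(t)\ne V$, choose an edge $ab$ of $G_{t+1}$ with $a\in H(t)$ and $b\notin H(t)$. An ordered pair $(a,b)$ can be chosen only for the core containing $a$.

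It is also chosen at most $2k$ times. Indeed, if it were chosen at times $t_1<\dots<t_{2k+1}$, there would be hops
$$(a,t_1)\to(b,t_{k+1})\to(a,t_{2k+1}).$$
Since $H$ is closed, this would give $b\in H(t_{k+1})$, a contradiction.

At most $W$ pairs $(H,t)$ have $H(t)=V$. Summing over the cores of the slab,
$$\sum|I'|\le2m\cdot2k+W=5W.$$
For each cell and each time $t$ that it occupies, put the vertex of one of its time-$t$ points into $A_t$. This proves the claim.

Now build the trees of Section 3.2 with $g=2$ and no B-nodes. The $W$ trees have total cost at most $(25+750\ell)W\Lambda$. The same Cauchy–Schwarz step gives $\Phi(z)=O(\log^2n)\,\Lambda$.

Thus $\max_v\Phi(v,t)$ is multiplied by at most $1-\Omega(1/\log^2n)$ every $3W$ steps. After $O(W\log^3n)$ steps it is below $1/n$. By (P3), some chain of hops then visits every vertex. An initial $W$ steps allow any prescribed start vertex. ∎

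**Tightness.** Let $2n\le m\le n^2/4$. Take two permanent paths on about $n/2$ vertices each, with $m-n+2$ edges between them. Present these edges one at a time, each for $x$ steps. A route between the paths must use one of them, and all $x$ of its appearances so far can be deleted. So $\Omega(xm)$ steps can be necessary even to reach a single prescribed vertex robustly.

## 7. What remains open

For constant degree and for planar graphs, one factor of $\log n$ still separates our bounds. For constant degree, the loss comes from the term $g\ell$ in Proposition 6, since the A-nodes are paid for separately at each scale. We conjecture that the lower bound of Theorem 2 is tight for every $\Delta$. For constant $\Delta$, this would give $T(n,\Delta)=\Theta(n\log^2n)$.
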